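\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\TT}{\mathcal T}
\newcommand{\q}{\mathsf q}

\begin{document}

\title[Strong rarefaction waves for the Boltzmann equation]{Hard-sphere Boltzmann equation with large planar perturbation of strong rarefaction waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard-sphere Boltzmann equation on the line, with two Maxwellian end states joined by rarefaction waves of arbitrary strength without vacuum. We prove that these waves are globally stable. Every nonnegative datum with a polynomial velocity bound and finite entropy relative to the end states generates a unique global solution, which converges to the rarefaction wave uniformly in space. No smallness or regularity is assumed. In particular, the solution issued from the discontinuous Riemann datum converges to the Euler solution as the Knudsen number $\varepsilon$ vanishes, with relative entropy $O(\varepsilon)$ uniformly in time. The proof combines a polynomially weighted comparison of the gain and loss terms with a new bound of the entropy flux by the entropy production, valid arbitrarily far from equilibrium.
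\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A gas of hard spheres whose state depends on one space coordinate obeys
\begin{equation}\label{BE}
\partial_tF+v_1\partial_xF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where $F(t,x,v)\ge0$, $t\ge0$, $x\in\R$ and $v\in\R^3$. The collision operator is $Q(f,g)=Q^+(f,g)-\nu_fg$, with
\[
Q^+(f,g)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f_*'g'\,d\sigma dv_*,\qquad \nu_f=\int_{\R^3}|v-v_*|f_*\,dv_* .
\]
Our conventions are the following.
\begin{enumerate}
\item The symbols $f_*,f',f_*'$ denote the values of $f$ at $v_*$ and at
\[
v'=\tfrac12(v+v_*+|v-v_*|\sigma),\qquad v_*'=\tfrac12(v+v_*-|v-v_*|\sigma).
\]
\item The measure $d\sigma$ has mass one. Note that $Q^+(f,g)=Q^+(g,f)$.
\item We write $d\pi=|v-v_*|\,d\sigma dv_*dv$. This measure is invariant under the exchange of $v$ with $v_*$, and of $(v,v_*)$ with $(v',v_*')$.
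\end{enumerate}

\subsection{Basic properties and the Riemann problem}\

\noindent$\bullet$ {\bf Entropy.} The Maxwellian with parameters $U=(\rho,u,\theta)$ is $M_U=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$. A scalar $u$ stands for $(u,0,0)$, and $\mu=M_{(1,0,1)}$. The relative entropy, the entropy production and the collision rate of a function $f(v)\ge0$ are
\begin{gather*}
H(f|M)=\int h(f|M)\,dv,\qquad h(f|M)=f\log\frac fM-f+M,\\
D(f)=\frac14\int(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\pi,\qquad \A(f)=\int ff_*\,d\pi .
\end{gather*}

\noindent$\bullet$ {\bf Rarefaction waves.} The fluid model associated with \eqref{BE} is the Euler system
\[
\rho_t+(\rho u)_x=0,\quad(\rho u)_t+(\rho u^2+p)_x=0,\quad\big(\rho(u^2+3\theta)\big)_t+\big(\rho u(u^2+5\theta)\big)_x=0,\qquad p=\rho\theta .
\]
Fix two different states $U_\pm=(\rho_\pm,u_\pm,\theta_\pm)$ with $\rho_\pm,\theta_\pm>0$ and $u_\pm\in\R$, and let $c_\pm=\sqrt{5\theta_\pm/3}$. Their Riemann problem is solved by one or two rarefaction waves, without vacuum, exactly when
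\begin{equation}\label{R}
\rho_-(2\pi\theta_-)^{-3/2}=\rho_+(2\pi\theta_+)^{-3/2}=:\kappa,\qquad 3|c_+-c_-|\le u_+-u_-<3(c_++c_-).
\end{equation}
We assume \eqref{R} throughout. We denote the solution by $U^R(x/t)$ and put $M^R=M_{U^R}$. The function $U^R$ is Lipschitz, piecewise smooth, and equal to $U_\pm$ near $\pm\infty$. Moreover $u^R$ is nondecreasing and $\rho^R=\kappa(2\pi\theta^R)^{3/2}>0$.

\subsection{Review of earlier results}
Liu, Yang, Yu and Zhao \cite{LYYZ} proved the stability of rarefaction waves for \eqref{BE}. Their perturbations are small in a Sobolev space weighted by one global Maxwellian, and the wave is restricted so that this Maxwellian can serve all its states; in particular $\sup\theta^R<2\inf\theta^R$. Composite waves of small strength are treated by Wang and Yu \cite{WY}. The Euler limit was justified for smooth flows by Caflisch \cite{Caf}, for rarefaction waves by Xin and Zeng \cite{XZ}, and for weak composite waves in \cite{HWWY,CKK}. All these results concern solutions near a smooth approximate profile.

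Large perturbations of strong rarefaction waves are understood for the barotropic Navier--Stokes system, by Matsumura and Nishihara \cite{MN}. For the heat-conducting system, Nishihara, Yang and Zhao \cite{NYZ} allow them when the adiabatic exponent is close to one. For the Boltzmann equation this problem was, to our knowledge, open. The natural tool is the relative entropy method \cite{Daf,DiP}, which proves the stability of rarefaction waves within the Euler system \cite{CFL,FKV}. Its kinetic version meets a known obstacle: the fluxes of energy and entropy are not controlled by the relative entropy. See \cite{SR}.

Polynomial velocity weights were developed near equilibrium by Gualdani, Mischler and Mouhot \cite{GMM}. Cao \cite{Cao} proved the pointwise inequality
\begin{equation}\label{cao}
\jb v^kQ^+(\mu,\jb\cdot^{-k})\le\frac ck\jb v+C_k\jb v^{-1}
\end{equation}
and its analogues for other cutoff kernels. He combined it with the entropy method of Duan, Huang, Wang and Yang \cite{DHWY} to treat data of large amplitude and small entropy. Recently Zhu \cite{Zhu} joined a nonlinear gain--loss comparison of this kind to the interaction functional of Bony and Cercignani \cite{Bony,Cer}. He obtained global well-posedness of \eqref{BE} for large data of finite entropy relative to a single Maxwellian, with a bound growing exponentially in time. His theorem does not cover different end states or the large-time behavior.

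\subsection{Notations and main results}\

\noindent$\bullet$ We write $\jb v=(1+|v|^2)^{1/2}$. The norm of $L^\infty_k$ is $\|f\|_k=\operatorname{ess\,sup}\jb v^k|f|$, where the supremum includes $x$ if $f$ depends on $x$. The exponent $k>8$ is fixed.

\noindent$\bullet$ The norm and scalar product of $L^2(dv)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Those of $L^2(d\pi)$ carry the index $\pi$. We put $\|\phi\|_\nu=\|\jb v^{1/2}\phi\|$.

\noindent$\bullet$ A solution on $[0,T^*)$ is a function $F\ge0$ which is bounded in $L^\infty_k$ on compact time intervals and satisfies \eqref{BE} in integral form along almost every characteristic.

\begin{thm}\label{main}
Let $U_\pm$ satisfy \eqref{R} and let $k>8$. Assume that $F_0\ge0$ and
\begin{equation}\label{data}
\|F_0\|_k+\int_{-\infty}^0H(F_0|M_{U_-})\,dx+\int_0^\infty H(F_0|M_{U_+})\,dx<\infty .
\end{equation}
Then \eqref{BE} has a unique global solution. It satisfies
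\begin{equation}\label{bounds}
\sup_{t\ge0}\|F(t)\|_k<\infty,\qquad\sup_{t>0}\int_\R H\big(F(t,x)\,\big|\,M^R(x/t)\big)\,dx<\infty,
\end{equation}
and, for every $l<k$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\big\|F(t)-M^R(\cdot/t)\big\|_l=0 .
\end{equation}
\end{thm}

The scaling $F^\varepsilon(t,x,v)=F(t/\varepsilon,x/\varepsilon,v)$ gives the following hydrodynamic limit.

\begin{cor}
Let $F^\varepsilon$ solve $\partial_tF^\varepsilon+v_1\partial_xF^\varepsilon=\varepsilon^{-1}Q(F^\varepsilon,F^\varepsilon)$ with datum $M_{U_-}1_{x<0}+M_{U_+}1_{x>0}$. Then, for all $l\ge0$ and $\tau>0$,
\[
\sup_{t>0}\int_\R H\big(F^\varepsilon(t,x)\,\big|\,M^R(x/t)\big)\,dx\le C\varepsilon,\qquad\lim_{\varepsilon\to0}\sup_{t\ge\tau}\|F^\varepsilon(t)-M^R(\cdot/t)\|_l=0 .
\]
\end{cor}

We add two comments.

\noindent$\bullet$ The ratio $\theta_+/\theta_-$ and the quantities in \eqref{data} may be arbitrarily large. The datum may be discontinuous and may contain vacuum.

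\noindent$\bullet$ The result concerns planar solutions and hard spheres. Riemann solutions containing a shock, a contact discontinuity or vacuum are not treated. We obtain no rate in \eqref{conv}.

\subsection{Strategy of the proof}
The first ingredient is the mechanism behind \eqref{cao}. When a fast particle meets a slow one, the gain term evaluated on $\jb v^{-k}$ is only $O(1/k)$ times the loss term. No reference temperature enters this comparison, so it applies across a wave of any strength. As in \cite{DHWY,Cao}, the remaining collisions have to be controlled by the entropy. The work lies in obtaining this control without any pointwise bound.

We compare $F$ with the wave at the same value of the mass coordinate of $F$, and we weight the relative entropy by the temperature of the wave. This is a kinetic form of the Lagrangian functional used for the Euler system in \cite{CFL}. The energy flux and the convective entropy flux then drop out. What remains is the stress and the quantity
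\[
\Sigma=\rho\int(v_1-u_1)F\log F\,dv,
\]
where $\rho$ and $u$ are the density and mean velocity of $F$. The main new estimate is
\[
|\Sigma|\le C\big(\sqrt{D\A}+D\big),
\]
with an absolute constant. The interaction functional controls $\A$, and we deduce that our functional grows at most like $\log t$.

The logarithm comes from the viscous dissipation inside the wave. A duality argument with the Chapman--Enskog correction removes it and shows that the functional has a limit. Hence the entropy produced per unit time tends to zero. This makes the weighted pointwise estimate a contraction at large times.

\subsection{Plan of the paper}
Section \ref{S2} collects standard tools. Section \ref{S3} contains the polynomially weighted estimates, and Section \ref{S4} the estimates for the entropy flux and the stress. Global existence is proved in Section \ref{S5}. The logarithm is removed in Section \ref{S6}, and the proof of Theorem \ref{main} is completed in Section \ref{S7}.

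\section{Preliminaries}\label{S2}

\begin{lem}\label{cov}
Let $f,g\ge0$, and let $\vartheta$ be the angle between $\sigma$ and $v-v_*$.
\begin{enumerate}
\item For fixed $v_*$, $\iint\cos^4(\vartheta/2)|v-v_*|f'\,d\sigma dv=\int|v-v_*|f\,dv$.
\item Let $E_{v,w}$ be the plane through $v$ orthogonal to $w-v$. Then
\[
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(w)}{|v-w|}\int_{E_{v,w}}g(z)\,dz\,dw .
\]
\item The integral of $Q^+(f,g)$ over almost every plane is at most $\|f\|_{L^1}\|g\|_{L^1}$. In particular, $Q^+$ is continuous from $L^1\times L^1$ to $L^1_{\rm loc}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two are the regular change of variables \cite{ADVW} and Carleman's representation; see \cite[Section 2]{Cao}. For the third, note that for every unit vector $n$ the variable $v'\cdot n$ is uniformly distributed, under $d\sigma$, on an interval of length $|v-v_*|$.
\end{proof}

\begin{lem}\label{quoted}
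The following statements hold.
\begin{enumerate}
\item (\cite{Lions,BD}) $\|\nabla Q^+(f,f)\|\le C\|\jb v^2f\|$.
\item (\cite{GLPS,DL}) If $F_n$ and $(\partial_t+v_1\partial_x)F_n$ are weakly relatively compact in $L^1_{\rm loc}$, then $\int F_n\varphi\,dv$ is relatively compact in $L^1_{\rm loc}$ for every $\varphi\in C_c(\R^3)$.
\item A probability density with $f'f_*'=ff_*$ almost everywhere is a Maxwellian.
\end{enumerate}
\end{lem}

The classical statement (3) needs no moments. Indeed, its hypothesis gives $\hat f(\xi+\zeta)=\hat f(\xi)\hat f(\zeta)$ for $\xi\perp\zeta$. The coordinates are therefore independent in every orthonormal basis, and the Kac--Bernstein theorem applies.

Put $\q=\sqrt{f'f_*'}-\sqrt{ff_*}$. Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$,
\begin{equation}\label{hell}
\|\q\|_\pi^2\le D(f),\qquad\|Q(f,f)\|_{L^1}\le2\sqrt{D(f)\A(f)} .
\end{equation}
For a Maxwellian $M$ let
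\[
\TT_M\phi=\sqrt{M'}\phi_*'+\sqrt{M_*'}\phi'-\sqrt M\phi_*-\sqrt{M_*}\phi .
\]
Then $L_M=\frac14\TT_M^*\TT_M$ is the linearized collision operator. Its kernel is spanned by $\sqrt M$, $v_i\sqrt M$ and $|v|^2\sqrt M$. We shall use
\begin{equation}\label{prod}
\|\phi\psi_*\|_\pi^2\le\|\phi\|_\nu^2\|\psi\|^2+\|\phi\|^2\|\psi\|_\nu^2,
\end{equation}
and the classical coercivity estimate \cite{Grad,CIP}
\begin{equation}\label{coer}
\|\TT_\mu\phi\|_\pi\ge c\|\phi\|_\nu\qquad\text{for }\phi\perp\ker L_\mu .
\end{equation}

\begin{lem}\label{burnett}
Let $A(v)=v_1^2-|v|^2/3$ and $B(v)=v_1(|v|^2-5)/2$. There exist $\hat A,\hat B$ with $L_\mu(\sqrt\mu\hat A)=\sqrt\mu A$ and $L_\mu(\sqrt\mu\hat B)=\sqrt\mu B$, such that $\sqrt\mu\hat A$, $\sqrt\mu\hat B$ and their gradients belong to $L^\infty_l$ for all $l$.
\end{lem}

\begin{proof}
Solutions in $L^2$ exist by \eqref{coer}. By Hilbert's formula \cite{CIP}, $L_\mu=\nu_\mu-\mathsf K$, where $\nu_\mu\sim\jb v$ is Lipschitz and $\mathsf K$ has the kernel
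\[
\mathsf k(v,w)=\frac{c_1}{|z|}\exp\Big(-\frac{|z|^2}8-\frac{(|v|^2-|w|^2)^2}{8|z|^2}\Big)-c_2|z|e^{-(|v|^2+|w|^2)/4},\qquad z=v-w .
\]
Thus $|\mathsf k|\le C|z|^{-1}e^{-c|z|^2}$ and $|\nabla_v\mathsf k|\le C\jb v|z|^{-2}e^{-c|z|^2}$. So $\mathsf K$ maps $L^2$ to $L^\infty$ and preserves $L^\infty_l$, while $\nabla\mathsf K$ maps $L^\infty_{l+1}$ to $L^\infty_l$. The claim for $\psi=\sqrt\mu\hat A$ follows by iterating $\psi=\nu_\mu^{-1}(\mathsf K\psi+\sqrt\mu A)$. The same applies to $\hat B$.
\end{proof}

Let $g_K=K\exp\big(-|v|^2/(4\max\theta^R)\big)$.

\begin{lem}\label{ent}
There exist $C$ and $K_0>1$ such that, for every value $M$ of $M^R$, every $f\ge0$ and every $K\ge K_0$, we have $g_K\ge M$ and, with $H=H(f|M)$,
\[
\|\sqrt f-\sqrt M\|^2\le H,\qquad\int\jb v^2|f-M|\le C(\sqrt H+H),\qquad\int_{f>g_K}(\jb v^2+\log K)f\le CH .
\]
\end{lem}

\begin{proof}
The first bound holds pointwise. For the second, use $z(f-M)\le h(f|M)+M(e^z-1-z)$ with $z=a\jb v^2\operatorname{sgn}(f-M)$ and $a=\min(c,\sqrt H)$, where $c$ is small. For the third, note that $\log(g_K/M)\ge1+c(\jb v^2+\log K)$ when $K$ is large.
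\end{proof}

The next lemma is one-dimensional. It goes back to \cite{Bony,Cer}, and we use it in nearly the form of \cite[Lemma 2.2]{Zhu}.

\begin{lem}\label{transport}
Let $(\partial_t+w_1\partial_x)W=S$ on a bounded time interval $I$, where $|W|+|S|\le C\jb w^{-5}$.
\begin{enumerate}
\item Let $v_1\in\R$, $\ell>0$ and $E\subset\R^3$. For almost every line $x_\tau=x+\tau v_1$, with $J_\tau=(x_\tau-\ell,x_\tau+\ell)$,
\[
\int_I\int_E|w_1-v_1||W(\tau,x_\tau,w)|\,dwd\tau\le\sup_{\tau\in I}\int_{J_\tau}\int_E|W|+\int_I\int_{J_\tau}\int_E\Big(|S|+\frac{|w_1-v_1|}\ell|W|\Big).
\]
\item If $W\ge0$, $\jb wW\in L^\infty(I;L^1)$ and $\mathsf m=\sup_I\|W\|_{L^1_{x,w}}$, then
\[
\int_I\int_\R\iint|v_1-w_1|W(t,x,v)W(t,x,w)\le\mathsf m^2+2\mathsf m\|S\|_{L^1_{t,x,w}} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi(z)=\operatorname{sgn}(z)(1-|z|/\ell)_+$, so that $\psi'=2\delta_0-\ell^{-1}1_{|z|<\ell}$. Testing the equation of $|W|$ with $\psi(y-x_\tau)\operatorname{sgn}(w_1-v_1)1_E(w)$ gives (1).

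For (2), consider $\int1_{(x-y)(v_1-w_1)<0}W(x,v)W(y,w)$, which lies in $[0,\mathsf m^2]$. Transport decreases it at the rate $\iiint|v_1-w_1|W(x,v)W(x,w)$, and the source changes it at a rate at most $2\mathsf m\|S(t)\|_{L^1}$. Both computations are justified by mollifying in space.
\end{proof}

\section{Polynomially weighted estimates for the Boltzmann operator}\label{S3}

We start with a form of \eqref{cao} in which the Maxwellian is replaced by an arbitrary function; compare \cite[Lemma 4.1]{Zhu}. Given $v$ and a small $\beta>0$, we split
\[
f=f^\flat+f^\sharp,\qquad f^\flat(w)=f(w)1_{\jb w<\beta\jb v}.
\]

\begin{lem}\label{gain}
There exist $\beta,\lambda\in(0,1)$, depending only on $k$, such that for $f,g\ge0$ and $l,l'\in[k-2,k]$,
\begin{align}
Q^+(f^\flat,g)(v)&\le\tfrac\lambda2\nu_f\|g\|_l\jb v^{-l},\label{slow}\\
Q^+(f,g)(v)&\le\tfrac\lambda2\nu_f\|g\|_l\jb v^{-l}+\tfrac\lambda2\nu_g\|f\|_{l'}\jb v^{-l'}+C\|f\|_{l'}\|g\|_l\jb v^{4-l-l'} .\label{bil}
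\end{align}
The same bounds hold, uniformly in $n$, if $|v-v_*|$ is replaced by $\min(|v-v_*|,n)$ in both $Q^+$ and $\nu$.
\end{lem}

\begin{proof}
Let $\jb w<\beta\jb v$, and let $d$ be the distance from the origin to $E_{v,w}$. The vectors $v$ and $w$ have the same component orthogonal to $v-w$. Hence $d^2\ge|v|^2-|w|^2$ and $\jb d^2\ge(1-\beta^2)\jb v^2$. Also $|v-w|\ge(1-\beta)\jb v$. Therefore
\[
\frac1{\pi|v-w|}\int_{E_{v,w}}\jb z^{-l}dz=\frac{2\jb d^{2-l}}{(l-2)|v-w|}\le\frac2{l-2}\,\frac{(1-\beta^2)^{1-l/2}}{(1-\beta)^2}\,|v-w|\jb v^{-l}.
\]
Since $l\ge k-2>6$, this gives \eqref{slow} for small $\beta$.

The integral of $g^\sharp$ over any plane is at most $C\|g\|_l\jb v^{2-l}$, and $\int f^\sharp|v-w|^{-1}dw\le C\|f\|_{l'}\jb v^{2-l'}$. So \eqref{bil} follows from
\[
Q^+(f,g)\le Q^+(f^\flat,g)+Q^+(g^\flat,f)+Q^+(f^\sharp,g^\sharp).
\]
For the truncated kernel, Carleman's integrand has the extra factor $\min(1,n/|z-w|)$, which is at most $\min(1,n/|v-w|)$.
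\end{proof}

The next estimate isolates the particles with large amplitude. The treatment of the quadratic term is Zhu's.

\begin{lem}\label{point}
Fix $K\ge K_0$ and put $\lambda_1=(1+\lambda)/2$. For $f\ge0$ let
\[
G=(f-g_K)_+,\qquad\J_f(v)=\int|w_1-v_1|G^\sharp(w)\,dw .
\]
If $N\ge\|f\|_k$, then for every $\delta>0$,
\[
\jb v^kQ^+(f,f)\le N\big(\lambda_1\nu_f+\delta+C_\delta\J_f\big)+C .
\]
\end{lem}

\begin{proof}
We have
\[
Q^+(f,f)\le2Q^+(f^\flat,f)+Q^+(g_K,g_K)+2Q^+(G^\sharp,g_K^\sharp)+Q^+(G^\sharp,G^\sharp).
\]
The first term is at most $\lambda N\nu_f\jb v^{-k}$. The second equals $\nu_{g_K}g_K\le C\jb v^{-k}$.

The plane integrals of $g_K^\sharp$ are at most $C\jb v^{-k}$. Splitting at $|w_1-v_1|=r$, we bound the third term by
\[
C\jb v^{-k}\int\frac{G^\sharp(w)}{|v-w|}\,dw\le C\jb v^{-k}\big(rN+r^{-2}\J_f\big).
\]
We take $r=c\delta$. If $N\ge1$, this has the required form. If $N<1$, the left side is at most $C\jb v^{-k}$.

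For the last term let $a(\omega)=\int_0^\infty rG^\sharp(v+r\omega)\,dr$. Then $a^2\le\|G^\sharp\|_{L^\infty}\int_0^\infty r^3G^\sharp(v+r\omega)\,dr$. In polar coordinates, and by symmetry,
\[
Q^+(G^\sharp,G^\sharp)(v)=\frac2\pi\int_{\mathbb S^2}\int_{e\in\mathbb S^2\cap\omega^\perp,\ |e_1|\le|\omega_1|}a(\omega)a(e)\,de\,d\omega .
\]
The inner domain has length at most $C|\omega_1|$. By the Cauchy--Schwarz inequality, this term is at most
\[
C\Big(\int|\omega_1|a^2\Big)^{1/2}\Big(\int a^2\Big)^{1/2}\le CN\jb v^{-k}\sqrt{\J_f\,\nu_f}.
\]
Young's inequality concludes the proof.
\end{proof}

\begin{lem}[Local existence]\label{local}
If $F_0\ge0$ and $\|F_0\|_k\le N_0$, then \eqref{BE} has a unique solution on $[0,c/N_0]$.
\end{lem}

\begin{proof}
Let $Q_n$ and $\nu^n$ correspond to the truncated kernel. By \eqref{bil}, $Q_n$ is a bounded bilinear map on $L^\infty_k$. The contraction principle gives a local solution $F_n$ of the equation with right side $Q_n^+(|F|,|F|)-\nu^n_{|F|}F$, and Duhamel's formula shows that $F_n\ge0$. The same formula and \eqref{bil} give, for $N(t)=\sup_{[0,t]}\|F_n\|_k$,
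\[
N(t)\le N_0+\lambda N(t)+CtN(t)^2 .
\]
Hence $F_n$ exists on $[0,c/N_0]$, with $N\le2N_0/(1-\lambda)$.

For $n<n'$ put $W=F_n-F_{n'}$ and $P=F_n+F_{n'}$. Then
\[
(\partial_t+v_1\partial_x+\tfrac12\nu_P^n)W=Q_n^+(P,W)-\tfrac12\nu_W^nP+(Q_n-Q_{n'})(F_{n'},F_{n'}).
\]
The two kernels differ by at most $|v-v_*|^2/n$, and $|v-v_*|\le\jb{v'}+\jb{v_*'}$. By \eqref{bil} with exponent $k-1$, the last term is $O(1/n)$ in $L^\infty_{k-2}$. Using \eqref{bil} with $l=k-2$ and $l'=k$, we obtain
\[
\sup_{[0,t]}\|W\|_{k-2}\le(\lambda+CtN_0)\sup_{[0,t]}\|W\|_{k-2}+O(1/n).
\]
After decreasing $c$, the sequence $F_n$ converges in $L^\infty_{k-2}$ to a solution. The same estimate without truncation proves uniqueness.
\end{proof}

\section{Estimates for the entropy flux and the stress}\label{S4}

In this section $f=f(v)\ge0$ is a nonzero element of $L^\infty_k$. No constant depends on $\|f\|_k$. We define $\rho$, $u$, $\theta_1$, $\theta_s$ and $\Sigma$ by
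\begin{gather*}
\rho=\int f,\qquad\rho u=\int vf,\qquad\rho\theta_1=\int(v_1-u_1)^2f,\\
\int f\log f=\rho\log\frac\rho{(2\pi e\theta_s)^{3/2}},\qquad\Sigma=\rho\int(v_1-u_1)f\log f .
\end{gather*}
Under the change $f\mapsto af(b(v-v_0))$, the quantities $\Sigma$, $D$ and $\A$ are all multiplied by $a^2b^{-7}$, and $\theta_1/\theta_s$ is unchanged. Such a change makes $f$ \emph{normalized}, which means $\rho=1$, $u=0$ and $\A=\A(\mu)$.

\begin{lem}\label{logratio}
For $E\subset\R^3$ let $\A_E=\int1_E(v)ff_*\,d\pi$. Then
\[
\int1_E(v)ff_*\Big|\log\frac f{f_*}\Big|\,d\pi\le C\big(D+\A_E^{3/4}\A^{1/4}\big).
\]
In particular $|\Sigma|\le C(D+\A)$.
\end{lem}

\begin{proof}
Let $\mathbb P=\A^{-1}ff_*\,d\pi$. By Lemma \ref{cov}(1), $\int\cos^4(\vartheta/2)(f'/f)\,d\mathbb P\le1$. Since $\cos^2(\vartheta/2)$ is uniformly distributed on $[0,1]$, the norm of $\log_+(f'/f)$ in $L^4(\mathbb P)$ is bounded by an absolute constant. By symmetry, the same holds with $f_*'$ in the numerator or $f_*$ in the denominator. With $\underline f=\min(f,f_*)$,
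\[
\Big|\log\frac f{f_*}\Big|=\log\frac{ff_*}{\underline f^2}\le\log_+\frac{ff_*}{f'f_*'}+\log_+\frac{f'}{\underline f}+\log_+\frac{f_*'}{\underline f}.
\]
The first term contributes at most $\A_E+8D$, because $a\log_+(a/b)\le a+2(a-b)\log(a/b)$. H\"older's inequality handles the other two. The last claim follows from
\[
\Sigma=\frac12\iint(v_1-v_{*1})ff_*\log\frac f{f_*}\,dv\,dv_* .\qedhere
\]
\end{proof}

\begin{lem}\label{compact}
If $f_n$ is normalized and $D(f_n)\to0$, then $f_n\to\mu$ in $L^1$.
\end{lem}

\begin{proof}
We follow the compactness scheme of \cite{Lions}, but here there is no bound on the energy or the entropy. Write $\nu_n=\nu_{f_n}$ and $Q_n^+=Q^+(f_n,f_n)$. Jensen's inequality gives $\nu_n\ge|v|$, so that $\int|v|f_n\le\A(\mu)$. The triangle inequality gives $\nu_n\ge\A(\mu)/2$. By \eqref{hell},
\begin{equation}\label{almost}
\|\nu_nf_n-Q_n^+\|_{L^1}\to0 .
\end{equation}

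Let $\tilde f_n=\min(f_n,Q_n^+/\nu_n)$. Then $\|Q^+(f_n,f_n-\tilde f_n)\|_{L^1}=\int\nu_n(f_n-\tilde f_n)\to0$. By Lemma \ref{cov}(3), the plane integrals of $\tilde f_n$ are uniformly bounded. Lemma \ref{cov}(2) then gives $Q^+(f_n,\tilde f_n)\le Cf_n*|\cdot|^{-1}$, which is bounded in $L^2+L^\infty$. With \eqref{almost}, this shows that $f_n$ is uniformly integrable.

Consequently $f_n^R=\min(f_n,R)1_{|v|\le R}$ tends to $f_n$ in $L^1$ as $R\to\infty$, uniformly in $n$. For fixed $R$, the sequence $Q^+(f_n^R,f_n^R)$ is relatively compact in $L^1$ by Lemma \ref{quoted}(1). By Lemma \ref{cov}(3), $Q_n^+$ is relatively compact in $L^1_{\rm loc}$. The functions $\nu_n$ are $1$-Lipschitz. Along a subsequence, $\nu_n$ converges locally uniformly and, by \eqref{almost} and tightness, $f_n\to f$ in $L^1$.

Since $|v-w|-|w|$ is bounded in $w$, the limit of $\nu_n$ is $\nu_f+b$, where $b=\lim\int|w|f_n-\int|w|f$. Thus $Q^+(f,f)=(\nu_f+b)f$. Integration in $v$ gives $b=0$. So the first moments converge and $f$ is normalized. By Fatou's lemma $f'f_*'=ff_*$, and Lemma \ref{quoted}(3) gives $f=\mu$.
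\end{proof}

\begin{lem}\label{near}
Let $M_0$ range over a compact set of Maxwellians, and put $\epsilon=\|\sqrt f-\sqrt{M_0}\|$. If $\epsilon$ and $D$ are small enough, there is a Maxwellian $M$, whose parameters $(\rho_M,u_M,\theta_M)$ are within $C\epsilon$ of those of $M_0$, with the following properties. Writing $\phi=\sqrt f-\sqrt M$ and $V=(v-u_M)/\sqrt{\theta_M}$,
\begin{gather*}
\|\phi\|\le\epsilon,\qquad\|\phi\|_\nu\le C\sqrt D,\\
\big|\Sigma+2\rho_M\sqrt{\theta_M}\,(B(V)\sqrt M,\phi)\big|\le CD^{3/4},\qquad\log\frac{\theta_1}{\theta_s}\ge\frac2{\rho_M}(A(V)\sqrt M,\phi)-CD^{3/4}.
\end{gather*}
\end{lem}

\begin{proof}
The map $U\mapsto\sqrt{M_U}$, with $u\in\R^3$, is a smooth injective immersion into $L^2$. Minimize $\|\sqrt f-\sqrt M\|$ over a fixed compact neighborhood of the given set. For small $\epsilon$ the minimizer is interior and within $C\epsilon$ of $M_0$, so $\phi\perp\ker L_M$. By scaling we may assume $M=\mu$.

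We have
\begin{equation}\label{qphi}
\q=\TT_M\phi+\phi'\phi_*'-\phi\phi_* .
\end{equation}
By \eqref{hell}, \eqref{prod} and \eqref{coer}, $c\|\phi\|_\nu\le\sqrt D+C\epsilon\|\phi\|_\nu$. Hence $\|\phi\|_\nu\le C\sqrt D$. Orthogonality then gives
\begin{equation}\label{mom}
|\rho-1|+|u|\le CD,\qquad\theta_1\ge1+2(A\sqrt\mu,\phi)-CD .
\end{equation}

We claim that
\begin{equation}\label{taylor}
\int\jb v\,\big|f\log f-\mu\log\mu-2(1+\log\mu)\sqrt\mu\,\phi\big|\,dv\le CD^{3/4}.
\end{equation}
Let $E=\{|\phi|>\sqrt\mu/2\}$. Outside $E$, Taylor's formula bounds the integrand by
\[
C\jb v^3\phi^2\le C\jb v^3\mu^{1/4}|\phi|^{3/2}.
\]
On $E$, the terms other than $f\log f$ also obey the second bound. Its integral is at most $C\|\phi\|^{3/2}$.

It remains to estimate $\int_E\jb vf|\log f|$. On $E$ we have $f\le9\phi^2$, so $\A_E\le C\int_E\jb vf\le CD$. For small $\epsilon$, the set $E_0=\{|v_*|\le1\}\setminus E$ fills at least half of the unit ball. Thus $\int_{E_0}|v-v_*|\,dv_*\ge c\jb v$, and $f_*\sim1$ on $E_0$. Restricting $v_*$ to $E_0$ in Lemma \ref{logratio} gives $\int_E\jb vf|\log f|\le CD^{3/4}$. This proves \eqref{taylor}.

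By orthogonality, \eqref{taylor} yields
\[
\int f\log f=\int\mu\log\mu+O(D^{3/4}),\qquad\int v_1f\log f=-2(B\sqrt\mu,\phi)+O(D^{3/4}).
\]
Together with \eqref{mom}, these give the last two assertions.
\end{proof}

Let $(\bar\rho,\bar u,\bar\theta)$ be a value of $U^R$ and $\bar p=\bar\rho\bar\theta$. The stress will appear in the combination
\begin{equation}\label{Gdef}
\G=\rho^2\theta_1+\bar p\big(\tfrac23\eta-\rho+\tfrac53\bar\rho\big),\qquad\eta=\int f\big(\log(f/\kappa)-1\big)\,dv .
\end{equation}
Since $\bar\rho=\kappa(2\pi\bar\theta)^{3/2}$, we have $\eta/\rho=\log(\rho/\bar\rho)-\frac32\log(\theta_s/\bar\theta)-\frac52$. With $\Phi(z)=z-1-\log z\ge0$, it follows that
\begin{equation}\label{Gpos}
\G=\rho\bar p\Big[\Phi\Big(\frac{\rho\theta_1}{\bar p}\Big)+\frac53\Phi\Big(\frac{\bar\rho}\rho\Big)+\log\frac{\theta_1}{\theta_s}\Big]\ge\rho\bar p\log\frac{\theta_1}{\theta_s}.
\end{equation}

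\begin{thm}\label{flux}
For every nonnegative $f\in L^\infty_k$,
\[
|\Sigma|\le C\big(\sqrt{D\A}+D\big),\qquad\G\ge-C\sqrt D .
\]
The first constant is absolute, and the second depends only on $U_\pm$.
\end{thm}

\begin{proof}
For $f=0$ we have $\Sigma=0$ and $\G>0$. Otherwise normalize $f$ and use $\|\sqrt f-\sqrt\mu\|^2\le\|f-\mu\|_{L^1}$. Lemmas \ref{compact} and \ref{near} provide an absolute $\delta_0>0$ such that
\begin{equation}\label{smallD}
D\le\delta_0\A\quad\Longrightarrow\quad|\Sigma|\le C\sqrt{D\A},\qquad\log(\theta_1/\theta_s)\ge-C\sqrt{D/\A}.
\end{equation}
This statement is scale invariant, so it holds for every $f$. If $D>\delta_0\A$, Lemma \ref{logratio} gives $|\Sigma|\le CD$. The first bound follows.

Let $r=\A/\rho^2$, so that $\int|v-u|f\le\rho r$. Gibbs' inequality against $\rho(8\pi r^3)^{-1}e^{-|v-u|/r}$ gives $\eta\ge-\rho\log(Cr^3/\rho)$. By \eqref{Gdef},
\[
\G\ge c-C\rho\log_+(Cr^3/\rho)\ge c-C\min\big(r^3,\A^{3/7}\big),
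\]
where we used $\log_+z\le\min(z,7z^{1/7})$. Suppose that $\G<0$. Then $r\ge c$, $\A\ge c$ and $\G\ge-C\sqrt\A$. This suffices if $D>\delta_0\A$. Otherwise \eqref{Gpos} and \eqref{smallD} give $\G\ge-C\sqrt{D/r}\ge-C\sqrt D$.
\end{proof}

\section{Global existence for large initial data}\label{S5}

Let $F_0$ satisfy \eqref{data}, and let $F$ be the maximal solution, defined on $[0,T^*)$. The quantities $\rho,\eta,\Sigma,D,\A$ now refer to $F(t,x,\cdot)$. Put $j=\int v_1F\,dv$. Since $k>8$, the local conservation laws hold. In particular, there is a Lipschitz function $m$, on compact time intervals, with
\[
\partial_xm=\rho,\qquad\partial_tm=-j,\qquad m(0,0)=0 .
\]

The function $y(z)=\rho^R(z)(z-u^R(z))$ satisfies $y'=\rho^R$. Let $z(y)$ be its inverse and $U^L(y)=U^R(z(y))$. Fix $y_0>0$ such that $U^L=U_\pm$ for $\pm y\ge y_0$. With a large parameter $t_0\ge1$, put
\[
s=t+t_0,\qquad\bar U(t,m)=(\bar\rho,\bar u,\bar\theta)=U^L(m/s).
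\]
Subscripts $t$ and $m$ on barred quantities denote derivatives in the variables $(t,m)$. The Euler equations become
\begin{equation}\label{lag}
\bar u_t=-\bar p_m=-\tfrac52\bar\rho\bar\theta_m,\qquad\bar\theta_t=-\tfrac23\bar p\bar u_m,\qquad\bar p_t=-\tfrac53\bar p\bar\rho\bar u_m .
\end{equation}
Moreover $\bar u_m\ge0$ and $|\bar U_t|+|\bar U_m|\le C/s$.

We always evaluate $\bar U$ at $m=m(t,x)$, and we define
\[
\bar M=M_{\bar U}=\kappa e^{-|v-\bar u|^2/2\bar\theta},\qquad\bar H=H(F|\bar M),\qquad\E(t)=\int_\R\bar\theta\bar H\,dx .
\]
We call $\E$ the relative energy. The derivatives of $\bar U$ vanish outside $\Omega_t=\{x:|m(t,x)|\le y_0s\}$. Until $t_0$ and $K$ are fixed in Lemma \ref{loggrowth}, constants $C$ depend on neither.

\begin{lem}\label{energy}
There is $A_0\ge1$, independent of $t_0$, such that $\E(0)\le A_0t_0$. For $0\le t_1<t_2<T^*$,
\begin{equation}\label{RE}
\E(t_2)-\E(t_1)\le\int_{t_1}^{t_2}\int_\R\mathcal R\,dxdt,\qquad\mathcal R=-\bar\theta D+\bar\theta_m\Sigma-\bar u_m\G .
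\end{equation}
Moreover, for every interval $J$,
\begin{equation}\label{length}
|\{x:m(t,x)\in J\}|\le C\big(|J|+\E(t)\big).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{ent}, $\bar H\ge c$ wherever $\rho\le\bar\rho/2$. This proves \eqref{length}. In the same way, \eqref{data} shows that $\rho(0,\cdot)$ is bounded below outside a set of finite measure. So $|\Omega_0|\le Ct_0$. Since $\bar H(0,\cdot)$ is bounded, $\E(0)\le A_0t_0$. As $j$ is bounded, the sets $\Omega_t$ remain bounded on compact time intervals.

Let $\zeta=\int v_1F(\log(F/\kappa)-1)\,dv$. Then $\partial_t\eta+\partial_x\zeta\le-D$. To see this, note that $F+\epsilon\mu$ solves \eqref{BE} up to the error $-\epsilon(Q(F,\mu)+Q(\mu,F))$. Testing with $\log((F+\epsilon\mu)/\kappa)$ produces an error $O(\epsilon|\log\epsilon|)$, and Fatou's lemma applies.

The set where $m/s$ equals a corner point of $U^L$ is negligible. Indeed, the corner points are nonzero, so almost everywhere on that set we would have $\rho=0$ and $j\ne0$. Hence, for a function $\bar a$ of $\bar U$ and a pair $(w,\varphi)$,
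\[
\partial_t(\bar aw)+\partial_x(\bar a\varphi)=\bar a(\partial_tw+\partial_x\varphi)+\bar a_tw+\bar a_m(\rho\varphi-jw).
\]
We apply this, term by term, to
\begin{align*}
\bar\theta\bar H&=\bar\theta\eta+\tfrac12\textstyle\int|v|^2F-\bar uj+\tfrac12\bar u^2\rho+\bar p,\\
\Psi:=\bar\theta\textstyle\int v_1h(F|\bar M)&=\bar\theta\zeta+\tfrac12\textstyle\int v_1|v|^2F-\bar u\int v_1^2F+\tfrac12\bar u^2j+\bar u\bar p .
\end{align*}
Since $\rho\zeta-j\eta=\Sigma$ and $\rho\int v_1^2F-j^2=\rho^2\theta_1$, we find
\[
\partial_t(\bar\theta\bar H)+\partial_x\Psi\le-\bar\theta D+\bar\theta_t\eta+\bar\theta_m\Sigma-\bar u_tj-\bar u_m\rho^2\theta_1+\bar u\bar u_t\rho+\bar p_t-j\bar p_m+\rho(\bar u\bar p)_m .
\]
By \eqref{lag}, the right side equals $\mathcal R$.

On a compact time interval, $\Sigma$ and $\G$ are bounded. Splitting at $|v|=\sqrt\ell$ gives $|\Psi|\le\sqrt\ell\,\bar\theta\bar H+O(\ell^{(6-k)/2})$. We test with $e^{-|x|/\ell}$, apply Gronwall's lemma and let $\ell\to\infty$. This shows that $\E$ is locally bounded and that \eqref{RE} holds. It holds for all $t_1<t_2$ because $F$ is continuous in time with values in $L^1_{\rm loc}$.
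\end{proof}

Let $G=(F-g_K)_+$. It solves $(\partial_t+v_1\partial_x)G=1_{F>g_K}Q(F,F)$. The $L^1_v$ norm of the right side is at most
\[
\mathcal S=\int1_{F>g_K}(v)\,|F'F_*'-FF_*|\,d\pi .
\]
The next estimate adapts \cite[Section 3]{Zhu}. What matters here is the coefficient of the entropy production.

\begin{lem}\label{bony}
Let $I\subset[0,T^*)$ be a compact interval, $\mathcal D=\int_I\int_\R D$ and $\E_I=\sup_I\E$. Then
\begin{gather}
\mathcal S\le C\sqrt{D\big(\A(G)+C_K\bar H\big)},\qquad\A\le\A(G)+C_K(1+\bar H),\label{SA}\\
\int_I\int_\R\A(G)\le C\Big(1+\frac{\E_I}{\log K}\Big)^2(1+\mathcal D)+C_K|I|\E_I .\label{AG}
\end{gather}
\end{lem}

\begin{proof}
We use $F\le G+g_K$ and $g_K'g_{K*}'=g_Kg_{K*}$. By Lemma \ref{ent},
\[
1_{F>g_K}FF_*\le GG_*+r_1,\qquad1_{F>g_K}F'F_*'\le G'G_*'+r_2,\qquad\int(r_1+r_2)\,d\pi\le C_K\bar H,
\]
with $r_1,r_2\ge0$. The bound for $\mathcal S$ follows from \eqref{hell} and the Cauchy--Schwarz inequality. The bound for $\A$ follows from the same expansion without the indicator.

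Since $\int|\sigma_1|\,d\sigma=\frac12$ and $|v-v_*||\sigma_1|=|v_1'-v_{*1}'|$,
\[
\tfrac12\A(G)\le\mathcal S+\int|\sigma_1|1_{F>g_K}F'F_*'\,d\pi\le\mathcal S+\iint|v_1-v_{*1}|GG_*+C_K\bar H .
\]
Let $X=\int_I\int_\R\A(G)$, which is finite. The mass of $G$ is at most $\mathsf m=C\E_I/\log K$. Lemma \ref{transport}(2) gives
\[
X\le C\mathsf m^2+C(1+\mathsf m)\sqrt{\mathcal D\,(X+C_K|I|\E_I)}+C_K|I|\E_I .
\]
Young's inequality yields \eqref{AG}.
\end{proof}

\begin{lem}\label{loggrowth}
For a suitable choice of $K$ and $t_0$,
\[
\E(t)+\int_0^t\int_\R D\le C\log(2+t),\qquad0\le t<T^* .
\]
\end{lem}

\begin{proof}
Let $I=[t_1,t_2]$ and $T=t_1+t_0$, with $t_2+t_0\le2T$. By Theorem \ref{flux} and $\bar u_m\ge0$,
\begin{equation}\label{Rbound}
\mathcal R\le-\bar\theta D+\frac CT\big(\sqrt{D(1+\A)}+D\big)1_{\Omega_t}.
\end{equation}
For large $t_0$, this gives
\begin{equation}\label{step}
\E(t_2)+2c\mathcal D\le\E(t_1)+\frac C{T^2}\int_I\int_{\Omega_t}(1+\A).
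\end{equation}

Suppose that $\E(t)\le2A_0s$ on $[0,t_2]$. By \eqref{length} and Lemma \ref{bony}, the last term of \eqref{step} is at most
\[
C_1+C\Big(\frac1{t_0}+\frac{A_0}{\log K}\Big)^2\mathcal D,
\]
where $C_1$ depends on $K$ and $A_0$ but not on $t_0$. Fix $K$, and then take $t_0$ large, so that the coefficient of $\mathcal D$ is at most $c$. Summing over dyadic intervals of $s$ gives
\[
\E(t)+c\int_0^t\int_\R D\le A_0t_0+C_1\big(1+\log_2(s/t_0)\big),\qquad t\le t_2 .
\]
If also $t_0\ge4C_1$, the right side is at most $\frac32A_0s$.

On compact time intervals, \eqref{RE} shows that $\E(t_2)-\E(t_1)\le C'(t_2-t_1)$ for some $C'$. So $\E$ has no upward jumps, and the assumption $\E\le2A_0s$ propagates to all of $[0,T^*)$.
\end{proof}

From now on $K$ and $t_0$ are fixed, and constants may depend on $F_0$. Let $I=[t_1,t]$, $N\ge\sup_I\|F\|_k$ and $x_\tau=x-(t-\tau)v_1$. Duhamel's formula and Lemma \ref{point} give
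\begin{equation}\label{duh}
\jb v^kF(t,x,v)\le e^{-\int_I\nu_F}\|F(t_1)\|_k+N\Big(\lambda_1+\delta|I|+C_\delta\int_I\J_F\Big)+C|I|,
\end{equation}
where $\nu_F$ and $\J_F$ are evaluated at $(\tau,x_\tau,v)$. On $E=\{\jb w\ge\beta\jb v\}$ we have $|w_1-v_1|\le C\jb w$. Lemma \ref{transport}(1) therefore gives
\begin{equation}\label{Jbound}
\int_I\J_F\le\sup_{\tau\in I}\int_{J_\tau}\int G+\int_I\int_\R\mathcal S+\frac C\ell\int_I\int_{J_\tau}\int\jb wG .
\end{equation}

\begin{thm}
The solution is global.
\end{thm}

\begin{proof}
We argue as in \cite{Zhu}. Suppose that $T^*<\infty$. By Lemmas \ref{bony} and \ref{loggrowth}, $\E$ is bounded and $\mathcal S\in L^1((0,T^*)\times\R)$. For $K'\ge K_0$, Lemma \ref{ent} bounds the first term on the right of \eqref{Jbound} by $C/\log K'+C_{K'}\ell$.

Take $\delta=1$. Choose $K'$ large, then $\ell$ small, and then $t_1$ close to $T^*$, so that the bracket in \eqref{duh} is at most $(1+\lambda_1)/2$. Then $\|F(t)\|_k$ is bounded on $[t_1,T^*)$. By Lemma \ref{local} the solution extends beyond $T^*$, a contradiction.
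\end{proof}

\section{Convergence of the relative energy}\label{S6}

\begin{lem}\label{CE}
If $T$ is large and $T\le t_1+t_0<t_2+t_0\le2T$, then
\[
\E(t_2)\le\E(t_1)+C(\log T)^{-2}.
\]
\end{lem}

\begin{proof}
Let $\Omega=\{(t,x):t_1\le t\le t_2,\ x\in\Omega_t\}$. Since $\mathcal R\le0$ outside $\Omega$, it suffices to bound $\iint_\Omega\mathcal R$. By Lemmas \ref{energy}--\ref{loggrowth},
\begin{equation}\label{known}
|\Omega_t|\le CT,\qquad\E(t)+\iint_\Omega D\le C\log T,\qquad\iint_\Omega\big(\A(G)+\bar H\big)\le CT\log T .
\end{equation}

\emph{Step 1. The test function.} Let $V=(v-\bar u)/\sqrt{\bar\theta}$. By \eqref{lag},
\[
Y:=\big(\partial_t+\bar\rho(v_1-\bar u)\partial_m\big)\log\bar M=\bar\rho\big(\bar u_mA(V)+\bar\theta^{-1/2}\bar\theta_mB(V)\big),
\]
where the derivatives are taken in the variables $(t,m)$. Define
\[
\xi=-\frac1{2\sqrt{\bar\theta}}\big(\bar u_m\hat A(V)+\bar\theta^{-1/2}\bar\theta_m\hat B(V)\big),\qquad\mathsf a=\TT_{\bar M}(\sqrt{\bar M}\xi).
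\]
By scaling, $L_{\bar M}(\sqrt{\bar M}\hat A(V))=\bar\rho\sqrt{\bar\theta}\sqrt{\bar M}A(V)$, and likewise for $\hat B$. Hence
\begin{equation}\label{dual}
(\mathsf a,\TT_{\bar M}\phi)_\pi=-2(Y\sqrt{\bar M},\phi)\quad\text{for all }\phi,\qquad\|\mathsf a\|_\pi\le C/T .
\end{equation}

Let $R=\frac12\sqrt{\log T}$. Put $\xi_R=\xi\,\varphi(|V|/R)$, where $\varphi$ is a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put $\mathsf a_R=\TT_{\bar M}(\sqrt{\bar M}\xi_R)$. By Lemma \ref{burnett},
\[
\|\mathsf a-\mathsf a_R\|_\pi\le CT^{-1}R^{-2},\qquad|\xi_R|\le CT^{-1}e^{R^2/4}=CT^{-15/16}.
\]
Let $\chi(y)\in[0,1]$ vanish within distance $T^{-1/4}$ of the corner points of $U^L$ and equal $1$ beyond distance $2T^{-1/4}$, with $|\chi'|\le CT^{1/4}$. Set $\Xi=\bar\theta\,\chi(m/s)\,\xi_R$. Away from the corners, the second derivatives of $\bar U$ are $O(T^{-2})$. So, as a function of $(t,m,v)$,
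\begin{equation}\label{Xi}
|\Xi|\le CT^{-15/16},\qquad|\Xi_t|+|\Xi_m|\le CT^{-27/16}.
\end{equation}
We shall compare $\mathcal R$ with
\[
\mathcal R_0=2\int\Xi\,\big(Q(F,F)-Y\bar M\big)\,dv .
\]

\emph{Step 2. The good set.} Let $\Omega'\subset\Omega$ be the set where $\chi=1$ and $\bar H+D\le\delta_1$. Here $\delta_1$ is so small that Lemma \ref{near} applies with $M_0=\bar M$. Let $M$ and $\phi$ be given by that lemma. Replacing the parameters of $M$ by $\bar U$ in its linear terms costs $O(\sqrt{\bar HD})$. With \eqref{Gpos}, we obtain
\[
\bar\theta_m\Sigma-\bar u_m\G\le-2\bar\theta(Y\sqrt{\bar M},\phi)+\frac CT\big(\sqrt{\bar HD}+D^{3/4}\big).
\]
By \eqref{qphi} and \eqref{prod}, $\|\q-\TT_{\bar M}\phi\|_\pi\le C\sqrt{\bar HD}$. Thus \eqref{dual} and \eqref{hell} give
\[
\mathcal R\le\bar\theta\big[(\mathsf a,\q)_\pi-\|\q\|_\pi^2\big]+\frac CT\big(\sqrt{\bar HD}+D^{3/4}\big).
\]
The bracket satisfies
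\[
(\mathsf a,\q)_\pi-\|\q\|_\pi^2=(\mathsf a,\mathsf a-\q)_\pi-\|\mathsf a-\q\|_\pi^2\le(\mathsf a_R,\mathsf a-\q)_\pi+\tfrac14\|\mathsf a-\mathsf a_R\|_\pi^2 .
\]

By \eqref{dual}, $(\mathsf a_R,\mathsf a)_\pi=-2\int Y\bar M\xi_R$. Put $\Delta=\xi_R'+\xi_{R*}'-\xi_R-\xi_{R*}$, so that $\mathsf a_R=\sqrt{\bar M\bar M_*}\,\Delta$. Then
\[
2\int Q(F,F)\xi_R=-\frac12\int\q\,\big(\sqrt{F'F_*'}+\sqrt{FF_*}\big)\Delta\,d\pi=-(\mathsf a_R,\q)_\pi+O\big(T^{-15/16}D^{1/2}\bar H^{1/4}\big).
\]
Here we used \eqref{prod} and $\|\sqrt F-\sqrt{\bar M}\|_\nu^2\le\int\jb v|F-\bar M|\le C\bar H^{1/2}$. Altogether, on $\Omega'$,
\[
\mathcal R-\mathcal R_0\le CT^{-2}R^{-4}+CT^{-15/16}\big(D^{1/2}\bar H^{1/4}+D^{3/4}\big).
\]
By \eqref{known} and H\"older's inequality,
\[
\iint_{\Omega'}(\mathcal R-\mathcal R_0)\le C(\log T)^{-2}+CT^{-3/16}\log T .
\]

\emph{Step 3. The bad set.} By \eqref{length} and \eqref{known}, $|\Omega\setminus\Omega'|\le CT^{7/4}$. By \eqref{SA}, the integral of $1+\A$ over this set obeys the same bound. From \eqref{Rbound}, \eqref{hell} and \eqref{Xi},
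\[
\mathcal R-\mathcal R_0\le CT^{-15/16}\big(\sqrt{D(1+\A)}+D+T^{-1}\big).
\]
Hence $\iint_{\Omega\setminus\Omega'}(\mathcal R-\mathcal R_0)\le CT^{-1/16}\log T$.

\emph{Step 4. Integration by parts.} Let $\partial=\partial_t+v_1\partial_x$ in the variables $(t,x)$. Then
\[
Q(F,F)-Y\bar M=\partial(F-\bar M)+\big((\rho-\bar\rho)v_1-(j-\bar\rho\bar u)\big)\bar M_m,
\]
and $|\partial\Xi|\le CT^{-27/16}(1+|\rho v_1-j|)$. Put $b=\int\jb v|F-\bar M|\,dv$. By Lemma \ref{ent} and \eqref{known}, $\int_{\Omega_t}b\,dx\le CT^{1/2}\log T$.

We have $\int F|\rho v_1-j|\,dv\le\A$. Also $\rho$ and $j$ are bounded where $b\le1$, and $\bar H\ge c$ where $b>1$. Therefore
\[
\int|F-\bar M|\big(1+|\rho v_1-j|\big)\,dv\le Cb+\A1_{b>1}\le C\big(b+\A(G)+\bar H\big).
\]
The function $\Xi$ is Lipschitz in $(t,x)$ and vanishes for $x\notin\Omega_t$. Integrating by parts,
\[
\Big|\iint_\Omega\mathcal R_0\Big|\le CT^{-15/16}\sup_t\int_{\Omega_t}b+CT^{-27/16}\iint_\Omega\big(b+\A(G)+\bar H\big)\le CT^{-3/16}\log T .
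\]
Adding the bounds of Steps 2--4 proves the lemma.
\end{proof}

\begin{cor}\label{limit}
The function $\E$ is bounded, and $\int_t^{t+1}\int_\R D\to0$ as $t\to\infty$.
\end{cor}

\begin{proof}
The errors in Lemma \ref{CE} are summable over dyadic values of $T$. So $\E(t_2)\le\E(t_1)+C/\log t_1$ for all large $t_1<t_2$. Since $\E\ge0$, it has a finite limit. Apply \eqref{step} on $[t,t+1]$. By \eqref{length} and Lemmas \ref{bony} and \ref{loggrowth}, its last term is $O(1/t)$. The second claim follows.
\end{proof}

\section{Convergence to the rarefaction wave}\label{S7}

We first prove local convergence in $L^1$, which needs no uniform pointwise bound.

\begin{lem}\label{L1}
Fix $\ell\ge1$ and let $\mathcal B=[t-\ell,t+\ell]\times[x_0-\ell,x_0+\ell]$. As $t\to\infty$, uniformly in $x_0$, the oscillation of $\bar U$ on $\mathcal B$ tends to zero, and
\[
\sup_{|\tau-t|\le\ell}\int_{|y-x_0|\le\ell}\int\jb v\,|F(\tau,y,v)-\bar M(t,x_0,v)|\,dvdy+\iint_{\mathcal B}\int|Q(F,F)|\longrightarrow0 .
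\]
\end{lem}

\begin{proof}
By Corollary \ref{limit} and Lemma \ref{ent}, the mass, energy and entropy on unit intervals are uniformly bounded. So the oscillation of $m$ on $\mathcal B$ is bounded, and that of $\bar U$ is $O(1/t)$. By Lemma \ref{bony}, $\iint_{\mathcal B}\A$ is bounded. The term containing $Q$ therefore tends to zero, by \eqref{hell}.

\emph{Step 1. Compactness.} Let $t_n\to\infty$, $x_n\in\R$ and $F_n(\tau,y,v)=F(t_n+\tau,x_n+y,v)$. Along a subsequence, $\bar M(t_n,x_n)\to M_0$ and $F_n\rightharpoonup F_\infty$ weakly in $L^1_{\rm loc}$. The limit solves $(\partial_\tau+v_1\partial_y)F_\infty=0$ on $\R^2\times\R^3$.

Apply Lemma \ref{quoted}(2) to a countable dense set of test functions, and use the energy bound for large velocities. Along a further subsequence, for almost every $(\tau,y)$, the functions $F_n(\tau,y,\cdot)$ converge narrowly to $F_\infty(\tau,y,\cdot)$, their first absolute moments converge, and $D(F_n(\tau,y))\to0$. If the limit is nonzero, then $\rho$, $u$ and $\A$ converge, with positive limits for $\rho$ and $\A$. By Lemma \ref{compact} and scaling, the limit is then a Maxwellian and the convergence holds in $L^1_v$. If the limit is zero, convergence in $L^1_v$ is clear.

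By uniform integrability, $F_n\to F_\infty$ in $L^1_{\rm loc}$. By Fatou's lemma, $\int_\R H(F_\infty(\tau,y)|M_0)\,dy\le C$ for almost every $\tau$.

\emph{Step 2. Identification of the limit.} Let
\[
d=M_0\min\big(|F_\infty/M_0-1|,1\big)^2\le Ch(F_\infty|M_0).
\]
Where $F_\infty\ne0$, write $F_\infty=M_0e^P$, with $P$ in the span of $1,v_i,|v|^2$. Then $d\sim M_0\min(|P|,1)^2$. Let $|P|_*$ be a norm on this span. We have $d\le C\jb v^4M_0\min(|P|_*,1)^2$. By compactness of the unit sphere, $\int d\,dv\ge c\min(|P|_*,1)^2$. Hence $d\le C\jb v^4M_0\int d\,dv$, and this also holds where $F_\infty=0$. So there is $r>0$ such that
\[
\int_{|v_1-a|\le r}d\,dv\le\frac12\int d\,dv\qquad\text{for every }a\in\R .
\]
Free transport gives $d(\tau,y,v)=d_0(y-\tau v_1,v)$ with $d_0\in L^1$. Taking $a=y/\tau$, we get for almost every $\tau>0$
\[
\frac12\iint d_0\le\iint_{|v_1-y/\tau|>r}d(\tau)=\iint_{|y|>r\tau}d_0 .
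\]
Letting $\tau\to\infty$ gives $d_0=0$, that is, $F_\infty=M_0$.

\emph{Step 3. Uniformity in time.} Let $\varphi(y)\ge0$ be a smooth cutoff and $R>0$. The function $\tau\mapsto\iint_{|v|\le R}\varphi|F_n-M_0|$ tends to zero in $L^1_{\rm loc}$. By the equation, so does its derivative. It therefore tends to zero locally uniformly. The velocities $|v|>R$ contribute at most $C/R$ to the weighted integral, by the energy bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Global existence and uniqueness were proved in Sections \ref{S3} and \ref{S5}.

\emph{Step 1. The uniform bound.} Fix $T_1\ge1$. Given $(t,x,v)$, let $x_0=\lfloor x\rfloor$, $M_0=\bar M(t,x_0)$, $W=F-M_0$ and $x_\tau=x-(t-\tau)v_1$. Below, $o(1)$ refers to $t\to\infty$ and is uniform over almost all $(x,v)$.

During a time $T_1/\jb{v_1}$, the point $x_\tau$ moves by at most $T_1$. Since $|w_1-v_1|\le2\jb w\jb{v_1}$, Lemma \ref{transport}(1) with $\ell=1$ and Lemma \ref{L1} give
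\begin{equation}\label{line}
\int_{t-T_1/\jb{v_1}}^t\int|w_1-v_1|\,|W(\tau,x_\tau,w)|\,dwd\tau=o(1).
\end{equation}
We have $\int|w_1-v_1|M_0\,dw\ge c\jb{v_1}$. It follows that, on $I=[t-T_1,t]$,
\[
\int_I\nu_F\ge cT_1-o(1).
\]

Next, $G\le|F-M|$ for every value $M$ of $M^R$. By Lemma \ref{L1}, the two terms containing $G$ in \eqref{Jbound}, with $\ell=1$, are $o(1)$. So is $\int_I\int_\R\mathcal S$, by Lemma \ref{bony} and Corollary \ref{limit}. Thus \eqref{duh} becomes
\[
\|F(t)\|_k\le\big(e^{-cT_1}+\lambda_1+\delta T_1+o(1)\big)\sup_{[t-T_1,t]}\|F\|_k+CT_1 .
\]
Choose $T_1$ large and then $\delta$ small. For large $t$ the bracket is at most $(1+\lambda_1)/2<1$. This proves the first bound in \eqref{bounds}.

\emph{Step 2. Uniform convergence to $\bar M$.} Let $|v|\le R$ and $T_1\ge1$. By Step 1, for every $r>0$,
\[
\|W\|_{L^1_w}\le Cr+r^{-1}\int|w_1-v_1||W|\,dw .
\]
So \eqref{line}, with $T_1\jb R$ in place of $T_1$, gives $\int_{t-T_1}^t\|W(\tau,x_\tau)\|_{L^1_w}\,d\tau=o(1)$. Now
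\[
(\partial_t+v_1\partial_x+\nu_{M_0})W=Q^+(W,F+M_0)-\nu_WF .
\]
By Lemma \ref{cov}(2) and the Cauchy--Schwarz inequality, the right side is at most $C_R\|W\|_{L^1_w}^{1/2}$ in absolute value. Hence $|W(t,x,v)|\le Ce^{-cT_1}+o(1)$. Since $T_1$ and $R$ are arbitrary and $\|F\|_k$ is bounded,
\begin{equation}\label{convbar}
\|F(t)-\bar M(t)\|_l\to0\qquad\text{for every }l<k .
\end{equation}

\emph{Step 3. Return to the space variable.} Put $Z(t,x)=s\,z(m(t,x)/s)-x$, so that $\bar U=U^R((x+Z)/s)$. Since $z'=1/\bar\rho$ and $z-y/\bar\rho=\bar u$,
\[
\partial_xZ=\frac{\rho-\bar\rho}{\bar\rho},\qquad\partial_tZ=\frac{\bar\rho\bar u-j}{\bar\rho}.
\]
By Lemma \ref{ent} and Corollary \ref{limit}, $\int_{-r}^r(|\partial_xZ|+|\partial_tZ|)\,dx\le C\sqrt r$ for all $r\ge1$ and all times. Take $r=s+|x|$. The oscillation of $Z$ on $[-r,r]$ is at most $C\sqrt r$ at each time. Its mean over this interval changes by at most $Ct/\sqrt r$ between the times $0$ and $t$. Hence
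\[
|Z(t,x)|\le C\sqrt{s+|x|}.
\]

Consequently there is $C_2$ such that, for $t\ge t_0$,
\[
|\bar U(t,m(t,x))-U^R(x/t)|\le Ct^{-1/2}\,1_{|x|\le C_2t}.
\]
Together with \eqref{convbar}, this proves \eqref{conv}. Finally,
\[
H(F|M^R)=\bar H+H(\bar M|M^R)+\int(F-\bar M)\log\frac{\bar M}{M^R}\,dv\le C\big(\bar H+|\bar U-U^R|^2\big)
\]
by Lemma \ref{ent}. This proves the second bound in \eqref{bounds} for $t\ge t_0$. For $0<t<t_0$, the functions $\bar U$ and $U^R(x/t)$ agree outside a fixed bounded interval, and the same inequality applies.
\end{proof}

\end{document}
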